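\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title{Cycle class maps and stable rationality of intersections of two quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ra}{\rightarrow}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cores}{\operatorname{cores}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\cEnd}{\mathcal{E}nd}

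\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ques}[prop]{Question}

\begin{document}

\begin{abstract}
We determine when a smooth intersection of two quadrics in $\bP^5$,
over a field of characteristic zero, is a direct factor of a rational
variety. The same criterion decides stable rationality, except possibly
when the intermediate Jacobian is simple and has real multiplication by
an order in which $2$ splits. Over $\bR$, the stably rational
threefolds are dense among those with nonempty connected real locus.
\end{abstract}

\maketitle

\section{Introduction}
Let $X\subset\bP^5$ be a smooth complete intersection of two quadrics
over a field $k$ of characteristic zero. Under what conditions is $X$
stably rational over $k$?

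For rationality the answer is known: $X$ is rational exactly when it
contains a line over $k$. This is due to Hassett and Tschinkel for
$k\subset\bC$ \cite{HTcycle,HTquad} and to Benoist and Wittenberg in
general \cite{BW}. Their obstruction does not apply to $X\times\bP^r$.
Stable rationality may fail in the presence of rational points, e.g.,
over $\bC(t)$ \cite{HTquad}, or over the real Puiseux series, even when
the real locus is connected \cite{CTPS}. On the other hand, Tschinkel
and Zhang \cite[\S 5]{TZ} recently found stably rational examples without
lines, using special fibrations in quartic del Pezzo surfaces. For a
related class of real quadric surface fibrations, Colliot-Th\'el\`ene
and Pirutka \cite{CTP} characterize universal $\CH_0$-triviality by the
vanishing of a class in $H^3$, and ask whether the resulting examples
are stably rational.

The variety $F$ of lines on $X$ is a principal homogeneous space over
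the intermediate Jacobian $(J,\theta)$, a principally polarized abelian
surface. A divisor $D$ on $F$ has a degree $D\cdot\theta$ and determines
an endomorphism $\phi_D$ of $J$. Suppose that $X$ contains no line over
$k$. We prove (Theorem~\ref{theo:main}) that the following are equivalent:
\begin{itemize}
\item $X\times Y$ is rational for some variety $Y$ over $k$;
\item $X$ is universally $\CH_0$-trivial;
\item $X(k)\neq\emptyset$, and $F$ carries a divisor $D$ of odd degree
such that $\phi_D$ is the cycle class map of a family of one-cycles on
$X$ parametrized by $J$, both defined over $k$.
\end{itemize}
{\em When $J$ is not simple over $k$, these conditions are equivalent to
the stable rationality of $X$.} In all cases they force the discriminant
of $\bZ[\phi_D]$ to be $1$ modulo $8$. We thus obtain a necessary and
sufficient criterion for stable rationality
(Corollary~\ref{coro:stable}), unless $J$ is simple with real
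multiplication by an order in which $2$ splits. The condition on cycles
is analogous to the existence of a universal codimension-two cycle,
introduced into these questions by Voisin \cite{Voisin}.

Over $\bR$, the condition on cycles follows from the connectedness of
$X(\bR)$. We deduce that among the irrational $X$ with nonempty
connected real locus, the stably rational ones are dense in the
Euclidean topology, as are the others (Corollary~\ref{coro:dense}).

The construction is as follows. We view $X$ as a moduli space of twisted
rank-two bundles on a curve $C$ of genus two. Comparing a variable
bundle with a fixed one gives an eight-dimensional quadratic bundle on
$C$, generically similar to a Pfister form. Its isotropic sections of
large degree form a variety that is rational as soon as the Pfister form
splits. As the bundle varies, the total space of these varieties is
always rational. When $X$ is universally $\CH_0$-trivial, the Pfister
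form depends only on a scalar parameter, and the total space is stably
birational to a product $X\times Y$. When $C$ covers a suitable curve of
genus one, we can compute $Y$ on that curve, where the moduli space is
a point.

\

Section~\ref{sect:review} collects facts on lines, conics, and vector
bundles. Spaces of isotropic sections are studied in
Section~\ref{sect:sections} and used to construct $Y$ in
Section~\ref{sect:factor}. In Section~\ref{sect:cycles} we express the
hypothesis of this construction in terms of cycles. The criteria are
proved in Section~\ref{sect:criteria}.

\

We do not settle stable rationality in the excluded case of real
multiplication. There the criterion is necessary, and when it holds we
only show that $X$ is a direct factor of a rational variety; see
Question~\ref{ques:RM}.

\section{Review of the geometry}
\label{sect:review}
Throughout, $K$ is a field extension of $k$, with absolute Galois group
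$\Gamma_K$, and $H^i(K)=H^i(K,\bZ/2)$. A smooth projective variety is
{\em universally $\CH_0$-trivial} if the degree map on $\CH_0$ is an
isomorphism over every $K$. For $V$ smooth, projective, and geometrically
connected, the Hochschild-Serre spectral sequence gives an exact sequence
$$0\ra\Pic(V_K)\ra\Pic(V_{\bar K})^{\Gamma_K}\stackrel{\partial}{\ra}\Br(K),$$
compatible with pullbacks and corestrictions.

\subsection{Lines and conics}
\label{subsect:lines}
Let $h$ be the hyperplane class of $X$. Let $C\ra\bP^1$ be the genus two
curve of rulings of the quadrics containing $X$, and $J$ its Jacobian.
The planes in these quadrics, or equivalently the conics on $X$, form an
\'etale $\bP^3$-bundle $\cC\ra C$. Write
$$X\stackrel{p}{\longleftarrow}\cL\stackrel{q}{\longrightarrow}F$$
for the universal line. We use the following standard facts; see
\cite{Reid}, \cite{Wang}, \cite[\S 2]{HTquad}, and \cite[\S 4]{BW}.
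\begin{itemize}
\item Let $\gamma_c$ be the class of a conic lying over $c\in C$. Then
$c\mapsto\gamma_c$ identifies $\Pic(C_{\bar K})$ with the classes of even
degree in $\CH^2(X_{\bar K})$, compatibly with Galois actions. The lines
correspond bijectively to the classes of degree one. Thus $F$ is a
principal homogeneous space over $J$, and $4[F]=0$ since $h^2$ has
degree four.
\item The morphism $p$ is finite of degree four.
\item The incidence map
$\iota=q_*p^*:\CH^2(X_{\bar K})\ra\Pic(F_{\bar K})$ takes a line $\ell$
to the theta divisor $\{\gamma_c-\ell:c\in C\}$. Hence
$\iota(y)=t_y^*\theta-\theta$ for $y\in J(\bar K)$, where $t_y$ is
translation.
\item The blowup of $X$ along a line is the blowup of $\bP^3$ along a
smooth curve.
\end{itemize}
If $F(K)=\emptyset$ then all zero-cycles on $F_K$, and all invariant
classes in $\CH^2(X_{\bar K})$, have even degree.

We also need Amer's theorem \cite{Amer}: two quadratic forms $Q_0,Q_1$
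over $K$ vanish on a common subspace of dimension $r$ if and only if
$Q_0+tQ_1$ vanishes on a subspace of dimension $r$ over $K(t)$. Combined
with Springer's theorem, it shows that $X$ has a rational point if it has
a zero-cycle of odd degree.

\subsection{Divisors on the variety of lines}
Let $D$ be a divisor on $F$ over $k$, of {\em degree} $n=D\cdot\theta$,
and put $m=D^2/2$. Define the endomorphism $\phi_D$ of $J$ by
\begin{equation}\label{eq:phi}
\iota(\phi_D(y))=t_y^*D-D.
\end{equation}
It is symmetric for the Rosati involution and satisfies
$\phi_D^2-n\phi_D+m=0$; we call $n$ its trace and $m$ its norm. For
$\gamma\in\CH^2(X_{\bar K})$ set
$$u_D(\gamma)=p_*q^*(\iota(\gamma)\cdot D).$$

\begin{lemm}\label{lemm:u}
The map $u_D$ multiplies degrees by $n$ and restricts to $\phi_D-n$ on $J$.
\end{lemm}
\begin{proof}
The first assertion is clear. On zero-cycles, $S=p_*q^*$ is the summation
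map, so $S(t_y^*\theta\cdot t_y^*D)=S(\theta\cdot D)-ny$. As $S$ vanishes
on products of two algebraically trivial divisors, this gives
$$u_D(y)+u_\theta(\phi_D(y))=-ny.$$
Taking $D=\theta$ over $\bar k$ shows that $u_\theta=-1$ on $J$, and the
second assertion follows.
\end{proof}

\begin{prop}\label{prop:split}
Suppose that $F(k)=\emptyset$ and $n$ is odd. Then
$n^2-4m\equiv1\pmod 8$. If $J$ is not simple over $k$, then $F$ contains
a smooth geometrically connected curve over $k$ of genus one and odd degree.
\end{prop}
\begin{proof}
By Lemma~\ref{lemm:u}, $u_D$ maps $F$ to the classes of degree $n$, and
$(\phi_D-n)[F]=n[F]$. So $\phi_D-2n$ kills $[F]$, which has order $2$ or
$4$. Its norm $m+2n^2$ must be even, whence the congruence. It follows
that $\bZ_2[\phi_D]\simeq\bZ_2\times\bZ_2$, with $\phi_D-2n$ a unit in
exactly one factor. The idempotent $e$ of that factor has trace one and
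norm zero, and $e[F]=0$.

Let $N\simeq\NS(J_{\bar k})^{\Gamma_k}$ be the lattice of symmetric
endomorphisms over $k$. The norm is a nondegenerate quadratic form on
$N\otimes\bQ$, by the Hodge index theorem. If $J$ contains an elliptic
curve over $k$, this form is isotropic, so the rational points of the
associated quadric are dense in its $2$-adic points. Choose
$e'\in N\otimes\bQ$ of trace one and norm zero with
$e'-e\in4N\otimes\bZ_2$. Then $e'$ is a symmetric idempotent,
$re'\in N$ for some odd $r$, and $re'[F]=0$.

Let $E\subset J$ be the image of $r-re'$, an elliptic curve. Its $2$-adic
Tate module is an orthogonal direct summand for the Weil pairing, so
$E\cdot\theta$ is odd. The class of $F/E$ is killed by $r$ and by $4$.
Thus $F/E$ has a rational point, and the fiber of $F\ra F/E$ over it is
the desired curve.
\end{proof}

\subsection{Twisted bundles}
\label{subsect:bundles}
Assume that $X(k)\ne\emptyset$ and let $\alpha\in\Br(C)$ be the class of
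$\cC\ra C$. The planes of a ruling $c$ through a point $x\in X$ form a
line in $\cC_c$. These lines define an $\alpha$-twisted bundle $\cE$ of
rank two on $X\times C$. In particular, $\alpha$ is the class of a
quaternion algebra. For general $c$, the restriction of $\cE$ to
$X\times\{c\}$ is geometrically the tautological subbundle of the quadric
$\Gr(2,4)\supset X$, with determinant $\cO_X(-1)$.

Over $\bar k$ the twisting is trivial. A theorem of Newstead
\cite{Newstead} (see also \cite{NR}) states that
$x\mapsto E_x:=\cE|_{\{x\}\times C}$ identifies $X_{\bar k}$ with the
moduli space of stable rank-two bundles on $C_{\bar k}$ with a fixed
determinant of odd degree.

\begin{lemm}\label{lemm:alpha}
\
\begin{enumerate}
\item The class $\alpha$ vanishes over $K(C)$ if and only if
$F(K)\neq\emptyset$.
\item For $c\in C(K)$ we have $\partial\iota(\gamma_c)=\alpha(c)$.
\end{enumerate}
\end{lemm}
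\begin{proof}
The generic form of the pencil is the sum of a hyperbolic plane and a
form $Q'$ of rank four, with discriminant extension $K(C)/K(t)$. The
class $\alpha$ vanishes precisely when $Q'$ is isotropic over $K(C)$.
This is equivalent to isotropy over $K(t)$ \cite[VII.3.1]{Lam}, so (1)
follows from Amer's theorem.

Incidence of conics and lines defines a divisor class on
$\cC_c\times F$ over $K$. Geometrically it is
$\cO(j)\boxtimes\iota(\gamma_c)$, where $jh$ is the class swept out by
the conics parametrized by a line of $\cC_c$. The integer $j$ does not
depend on $c$. On a smooth quadric, the planes of one ruling through a
point sweep out the tangent hyperplane section once, so $j=1$. Thus
$\partial\iota(\gamma_c)=-\partial\cO(1)=\alpha(c)$.
\end{proof}

\section{Spaces of isotropic sections}
\label{sect:sections}
Let $B$ be a smooth, projective, geometrically connected curve of genus
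$g$ over $k$. Let $b$ be the sum of $g$ and the degree of some closed
point. By Riemann-Roch, every vector bundle of slope $\mu$ on $B_K$ has a
line subbundle of degree at least $\mu-b$.

A {\em quadratic bundle} $(\cV,\psi)$ on $B_K$ is a vector bundle with an
everywhere nondegenerate quadratic form with values in $\cO$. It has
degree zero. We write $\psi(v,w)=\psi(v+w)-\psi(v)-\psi(w)$.

We start with a version of Cassels' argument on small zeros of quadratic
forms; cf.~\cite{Pfister}. We need the bound to be independent of $K$.

\begin{lemm}\label{lemm:small}
A generically isotropic quadratic bundle of rank at most eight on $B_K$
has an isotropic line subbundle of degree at least $-7b$.
\end{lemm}
\begin{proof}
Let $\Lambda$ be an isotropic line subbundle of maximal degree $-a$, and
suppose that $a>7b$. Then $\cV/\Lambda$ has a line subbundle $N$ of
positive degree. Let $\cG\subset\cV$ be its preimage.

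If $\psi|_{\cG}=0$, then $\cG$ contains an isotropic line subbundle of
degree greater than $-a/2-b>-a$. If $\psi|_{\cG}\ne0$ and
$\cG\subset\Lambda^\perp$, we get a nonzero map $N^2\ra\cO$, which is
impossible. Otherwise
$$\Lambda\otimes N^2\ra\cG,\qquad
\lambda\otimes v^2\mapsto\psi(v)\lambda-\psi(\lambda,v)v$$
is well defined and nonzero, with isotropic image of degree greater
than $-a$. Each case is a contradiction.
\end{proof}

Put $b'=21b$ and fix a line bundle $L$ on $B$ of degree $d\ge5(2g+b')$.
Consider the affine scheme
$$W(\cV)=\{v\in H^0(\cV\otimes L):\psi(v)=0\in H^0(L^2)\},$$
with its reduced structure.

\begin{prop}\label{prop:sections}
Let $(\cV,\psi)$ be a semistable quadratic bundle of rank eight on $B_K$,
hyperbolic over $K(B)$. Then $W(\cV)$ is geometrically integral of
dimension $6d+7(1-g)$, and rational over $K$.
\end{prop}
\begin{proof}
Applying Lemma~\ref{lemm:small} four times, each time passing to the
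orthogonal complement modulo the isotropic line, we obtain a Lagrangian
subbundle $\Lambda\subset\cV$. It is an iterated extension of line
bundles of degrees at least $-7b$. By semistability these degrees are at
most $b'$. Write
$$A=H^0(\Lambda\otimes L),\quad A'=H^0(\Lambda^\vee\otimes L),\quad
U=H^0(L^2),$$
so that $H^0(\cV\otimes L)$ is an extension of $A'$ by $A$. The fiber of
$W(\cV)\ra A'$ over $x$ is given by affine-linear equations, whose linear
part is the contraction $m_x:A\ra U$. We claim that
$$I=\{(x,\lambda)\in A'\times U^\vee:\lambda\neq0,\ \lambda\circ m_x=0\}$$
has dimension less than $\dim A'$.

To check this we work over $\bar K$. Given $\lambda\neq0$, let $\Delta$
be an effective divisor of minimal degree $\rho\geq 1$ such that
$\lambda$ kills $H^0(L^2(-\Delta))$. Then $\rho\le d+1$. Indeed, write
$L^2=L_1\otimes L_2$ with degrees $d+1$ and $d-1$. As
$h^0(L_1)>h^0(L_2)$, some nonzero $s\in H^0(L_1)$ satisfies
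$\lambda(sH^0(L_2))=0$.

It follows that $U\ra H^0(L^2|_\Delta)$ is surjective and $\lambda$ is a
functional on the target. The functionals with given $\rho$ therefore
depend on at most $2\rho$ parameters. By minimality, $\lambda$ kills no
nonzero submodule of $L^2|_\Delta$, so it induces a perfect pairing
between the $4\rho$-dimensional spaces
$$H^0(\Lambda\otimes L|_\Delta)\quad\text{and}\quad
H^0(\Lambda^\vee\otimes L|_\Delta).$$
A line bundle of degree $\nu$ has $h^1\le\max(0,2g-1-\nu)$. Hence the
images of $A$ and $A'$ in these spaces have codimension at most
$4\epsilon$, where
$$\epsilon=\max(0,2g-1+b'+\rho-d)\le2g+b'.$$
The pairing $\lambda(m_x(a))$ on $A'\times A$ thus has rank at least
$4\rho-8\epsilon$. This exceeds $2\rho$, because $\epsilon>0$ forces
$\rho>4(2g+b')$. The fiber of $I$ over $\lambda$ therefore has
codimension greater than $2\rho$ in $A'$, proving the claim.

Let $A'_j\subset A'$ be the locus where $m_x$ has cokernel of dimension
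$j$. The claim gives $\dim A'_j+j<\dim A'$ for $j\geq1$. So $A'_0$ is
dense, and over it $W(\cV)$ is a torsor under a vector bundle, of total
dimension
$$\dim A+\dim A'-\dim U=6d+7(1-g).$$
This open subset is rational over $K$, and its complement has smaller
dimension. Counting equations, every geometric component of $W(\cV)$ has
at least the displayed dimension. The open subset is therefore dense.
\end{proof}

Now let $(\cV,\psi)$ be semistable and generically similar to a
three-fold Pfister form, with symbol $\sigma\in H^3(K(B))$. Recall that
such a form is isotropic if and only if it is hyperbolic, if and only if
its symbol vanishes \cite[Th.~12.2]{MS}. We say that $K'/K$ {\em splits}
$\sigma$ if $\sigma$ vanishes over $K'(B)$, and call $W(\cV)$ a
{\em splitting variety} for $\sigma$. It is geometrically integral, by
Tsen's theorem and Proposition~\ref{prop:sections}.

\begin{coro}\label{coro:compare}
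Let $W_1,W_2$ be splitting varieties over $K$ for symbols
$\sigma_1,\sigma_2$, possibly on different curves. If the same extensions
of $K$ split $\sigma_1$ and $\sigma_2$, then $W_1$ and $W_2$ are stably
birational over $K$.
\end{coro}
\begin{proof}
The generic point of $W_1$ is a nonzero isotropic vector, so $K(W_1)$
splits $\sigma_1$, hence $\sigma_2$. Thus $W_2$ is rational over
$K(W_1)$. Symmetrically, $W_1$ is rational over $K(W_2)$. Both are stably
birational to $W_1\times_KW_2$.
\end{proof}

\section{Construction of the complementary factor}
\label{sect:factor}
Keep $B$ and $L$ as in Section~\ref{sect:sections}, with $g\ge1$. Let
$M$ be a variety over $k$ with a point $x_0\in M(k)$, and let
$\beta\in\Br(B)$. Let $\cE$ be a $\beta$-twisted rank-two bundle on
$M\times B$ which identifies $M_{\bar k}$ with the moduli space of stable
bundles with a fixed determinant of odd degree. Thus $\dim M=3g-3$. We
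write $E_x$ for the bundle at $x$, and $E_0$ for $E_{x_0}$. The main
example is $(M,B,\beta)=(X,C,\alpha)$.

\subsection{The invariant}
Let $\hat M\ra M$ be the $\bG_m$-torsor of isomorphisms
$\hat x:\det E_0\ra\det E_x$, with base point $\hat x_0$ the identity.
By Section~\ref{subsect:bundles}, $\hat X$ is the punctured affine cone
over $X$.

The bundle $\cHom(E_0,E_x)$ is untwisted, and $\hat x$ makes the
determinant an $\cO$-valued quadratic form on it. We obtain quadratic
bundles
$$\cV_{\hat x}=\cHom(E_0,E_x)\oplus\cEnd(E_0),\qquad
\psi=\det\perp(-\det).$$
They are semistable, since tensor products preserve semistability in
characteristic zero.

For $\hat x\in\hat M(K)$, choose an isomorphism $v:E_0\ra E_x$ over
$K(B)$. The generic fiber of $\cV_{\hat x}$ is the tensor product of
$\langle\det v,-1\rangle$ with the norm form of the quaternion algebra
$\cEnd(E_0)$. It is similar to the Pfister form with symbol
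$$\xi(\hat x)=(\det v)\cup\beta\in H^3(K(B)).$$
This does not depend on $v$, and
\begin{equation}\label{eq:xi}
\xi(\hat x_0)=0,\qquad\xi(c\hat x)=\xi(\hat x)+(c)\cup\beta
\quad\text{for }c\in K^*.
\end{equation}
We may choose $v$ to be an isomorphism near any given point of
$\hat M_{k(B)}$. Hence the $\xi(\hat x)$ are the values of an unramified
class on $\hat M_{k(B)}$. This is a variant of the invariant of
Colliot-Th\'el\`ene and Skorobogatov \cite{CTS} used in \cite{CTP}.

\begin{defi}
We say that $\xi$ is {\em neutral} if the generic point of $M$ admits a
lift $\hat\eta\in\hat M(k(M))$ with $\xi(\hat\eta)=0$.
\end{defi}

\subsection{The total space}
Let $P\ra\hat M$ be the family of the splitting varieties
$W(\cV_{\hat x})$, i.e.,
$$P=\{(\hat x,v,w):\ v:E_0\ra E_x\otimes L,\ \
w:E_0\ra E_0\otimes L,\ \ \det v=\det w\}.$$
Its restriction to $\bG_m\cdot\hat x_0$ is
$$Y=\{(c,v,w)\in\bG_m\times H^0(\cEnd(E_0)\otimes L)^2:\det v=c\det w\}.$$
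Each is cut out by $h^0(L^2)$ equations in a vector bundle over its base.
The geometric fibers are irreducible of the expected dimension, so every
component dominates the base. Thus $P$ and $Y$, with their reduced
structures, are geometrically integral.

The next proof uses elementary modifications, a standard tool in the
birational study of moduli of bundles; see, e.g., \cite{KS}.

\begin{prop}\label{prop:P}
The variety $P$ is rational over $k$.
\end{prop}
\begin{proof}
The bundle $\cEnd(E_0)\otimes L$ is globally generated, so by Bertini's
theorem $\det w$ has a reduced zero divisor $\Delta_w$ for general $w$.
We restrict to the open subset of $P$ where this holds; it contains
points $(\hat x_0,w,w)$. There $\hat x$ is determined by $(x,v,w)$, so
this subset is a $\bG_m$-torsor over
$$P'=\{(x,[v],w):\operatorname{div}(\det v)=\Delta_w\text{ is reduced}\}.$$
We have $\dim P'=3(g-1)+6d+7(1-g)=6d+4(1-g)$.

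Let $T$ parametrize pairs consisting of such a $w$ and a section of the
conic bundle $\bP(E_0)$ over $\Delta_w$. Over the generic $w$, it is the
Weil restriction of a conic with a rational point, namely
$\ker(w|_{\Delta_w})$. Hence $T$ is rational, of dimension
$4(d+1-g)+2d=\dim P'$.

Consider the morphism
$$P'\ra T,\qquad(x,[v],w)\mapsto(w,\ker(v|_{\Delta_w})).$$
The map $v$ identifies $E_x\otimes L$ with the subsheaf of
$E_0(\Delta_w)$ of sections with polar parts in $\ker(v|_{\Delta_w})$.
So the image of a geometric point determines $E_x$, hence $x$. It also
determines $[v]$, because $E_x$ is simple. The morphism is injective,
and therefore birational.
\end{proof}

\begin{theo}\label{theo:factor}
If $\xi$ is neutral then $M\times Y$ is stably rational over $k$.
\end{theo}
\begin{proof}
The lift $\hat\eta$ identifies $k(\hat M)$ with $K=k(M)(c)$, the generic
point being $c\hat\eta$. By (\ref{eq:xi}),
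$$\xi(c\hat\eta)=(c)\cup\beta=\xi(c\hat x_0).$$
So the generic fibers of $P\ra\hat M$ and $M\times Y\ra M\times\bG_m$ are
splitting varieties over $K$ for the same symbol. Apply
Corollary~\ref{coro:compare} and Proposition~\ref{prop:P}.
\end{proof}

\subsection{Passage to genus one}
From now on, $\xi$ and $Y$ are those attached to $(X,C,\alpha)$ and a
point $x_0\in X(k)$.

\begin{prop}\label{prop:Y}
If $F$ contains a smooth geometrically connected curve $Z$ over $k$ of
genus one and odd degree $n$, then $Y$ is stably rational over $k$.
\end{prop}
\begin{proof}
Let $Z'=\Pic^n(Z)$ and let $\nu:Z\ra Z'$ be the map $z\mapsto nz$, of
degree $n^2$. The curve $Z$ has a divisor of degree $4n$ over $k$, namely
$\iota(h^2)|_Z$. So the period of $Z'$ divides $4$ and its index divides
$4n$. These have the same prime factors, whence $Z'$ has a divisor
$\mathfrak d$ of degree four over $k$. Put $B=\Pic^2(Z')$ and define
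$$\pi:C\ra B,\qquad
c\mapsto\nu_*(\iota(\gamma_c)|_Z)-\tfrac{n-1}{2}\mathfrak d.$$
Geometrically, $c\mapsto\iota(\gamma_c)|_Z$ is an Abel-Jacobi embedding
followed by the restriction $J\simeq\Pic^0(F)\ra\Pic^0(Z)$, and has degree
$Z\cdot\theta=n$. Thus $\pi$ has odd degree $n^3$.

Let $\beta\in\Br(B)$ be the class of the conic bundle $\Sym^2(Z')\ra B$.
Its value at a point of $B(K)$ is the image of that point under
$\partial$. Since $\nu_*$ multiplies $\partial$ by $\deg\nu$,
Lemma~\ref{lemm:alpha} gives $\pi^*\beta=n^2\alpha=\alpha$.

By Atiyah \cite{Atiyah}, $\Sym^2(Z')$ is geometrically the
projectivization of a stable bundle of odd degree, and such a bundle is
determined by its determinant. So we are in the setting of this section
with $M$ a point. The corresponding variety $Y_B$ coincides with the
total space $P$, and is rational by Proposition~\ref{prop:P}.

The generic fibers of $Y\ra\bG_m$ and $Y_B\ra\bG_m$ are splitting
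varieties over $k(c)$ for $(c)\cup\alpha$ and $(c)\cup\beta$. These
symbols are split by the same fields, because $\pi$ has odd degree. We
conclude by Corollary~\ref{coro:compare}.
\end{proof}

\section{Cycles and neutrality}
\label{sect:cycles}
We continue to assume that $X$ has a rational point $x_0$.

\subsection{Zero-cycles and divisors of odd degree}
\begin{prop}\label{prop:CH0}
If $X$ is universally $\CH_0$-trivial then $\xi$ is neutral.
\end{prop}
\begin{proof}
Send a closed point $x\in X_K$ to
$$\cores_{K(x)/K}\xi(\hat x)\in H^3(K(C))/(K^*\cup\alpha),$$
which is independent of the lift $\hat x$ by (\ref{eq:xi}). We check that
this respects rational equivalence. Let $R\ra X_K$ be a smooth projective
curve and $f\in K(R)^*$. Choose a rational section $\hat r$ of
$\cO(-1)|_R$ whose divisor is disjoint from that of $f$. Consider
$(f)\cup\xi(\hat r)$ on the curve $R_{K(C)}$. At a zero or pole $z$ of $f$
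its residue is $\operatorname{ord}_z(f)\,\xi(\hat r(z))$. At a zero or
pole $z$ of $\hat r$ its residue is a multiple of $(f(z))\cup\alpha$. It
is unramified elsewhere. The corestrictions of the residues add up to
zero \cite[Prop.~2.2]{Rost}, so the divisor of $f$ is sent to zero.

For $K=k(X)$, the generic point is rationally equivalent to $x_0$. Thus
$\xi(\hat\eta)\in K^*\cup\alpha$ for any lift $\hat\eta$, and it remains
to rescale the lift.
\end{proof}

\begin{prop}\label{prop:odd}
If $\xi$ is neutral and $F(k)=\emptyset$, then $F$ carries a divisor of
odd degree over $k$.
\end{prop}
\begin{proof}
A lift $\hat\eta$ with $\xi(\hat\eta)=0$ is a rational section of
$\cO_X(-1)$. Its divisor has a component $\Sigma$ of odd multiplicity and
class $ah$, with $a$ odd. By (\ref{eq:xi}), the residue of
$\xi(\hat\eta)$ along $\Sigma_{k(C)}$ is $\alpha$. So $\alpha$ vanishes
over $k(\Sigma)(C)$, and Lemma~\ref{lemm:alpha} gives a rational map
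$\Sigma\dashrightarrow F$. Choose a smooth projective model of $\Sigma$
with morphisms $j$ to $X$ and $f$ to $F$.

Let $G\in\CH^2(F\times F)$ be the correspondence $f_*j^*p_*q^*$, and put
$D_1=f_*j^*h$. On the $2$-adic homology of $F_{\bar k}$, it acts as follows:
\begin{itemize}
\item on $H_0$, by $a$;
\item on $H_1$, with some trace $\tau$;
\item on $H_2$, by $z\mapsto(z\cdot\theta)D_1$, since
$p_*q^*z=(z\cdot\theta)h$;
\item on $H_3$, by zero, since $H_5(X_{\bar k})=0$;
\item on $H_4$, by a multiple of $\deg p=4$.
\end{itemize}
The intersection of $G$ with the diagonal is a zero-cycle on $F$, so has
even degree. The Lefschetz formula gives
$$1+\tau+D_1\cdot\theta\equiv0\pmod2.$$
If $D_1$ has odd degree we are done, so assume that $\tau$ is odd.

Let $I\in\Pic(F\times F)$ be the incidence correspondence $q_*p^*p_*q^*$.
Its cohomology class is $\theta_1+\theta_2\pm\wp$, where the $\theta_i$
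come from the factors and $\wp\in H^1\otimes H^1$ is the Poincar\'e
class. Writing $\theta$ and $\wp$ in a symplectic basis, one sees that
$\theta_1\wp$ is, modulo two, the component of the diagonal in
$H^3\otimes H^1$. Thus the divisor
$D_2=\mathrm{pr}_{1*}(G\cdot I)$ has degree
$$G\cdot\theta_1^2+G\cdot\theta_1\theta_2\pm G\cdot\theta_1\wp
\equiv2a+2D_1\cdot\theta+\tau\equiv1\pmod2.\qedhere$$
\end{proof}

\subsection{Descent of one-cycles}
Write
$$\bar H^3_{nr}(X_K)=H^3_{nr}(X_K,\bQ/\bZ(2))/H^3(K,\bQ/\bZ(2)).$$
This vanishes for all $K$ if $X$ is universally $\CH_0$-trivial
\cite{Merkurjev}. It is always killed by four: $q_*p^*[x_0]$ is a
zero-cycle of degree four on $F$, and $X$ is rational over the residue
fields of its points. Set
$$A(K)=\{\gamma\in\CH^2(X_{\bar K})^{\Gamma_K}:\partial\iota(\gamma)=0\}.$$
The following makes explicit, for our threefolds, an exact sequence of
Colliot-Th\'el\`ene and Kahn \cite{CTK}.

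\begin{prop}\label{prop:H3}
The group $\bar H^3_{nr}(X_K)$ is isomorphic to the cokernel of
$\CH^2(X_K)\ra A(K)$.
\end{prop}
\begin{proof}
We use \'etale motivic cohomology and the exact sequence
\cite[Prop.~2.9]{Kahn}
$$0\ra\CH^2(X_K)\ra H^4(X_K,\bZ(2))\ra H^3_{nr}(X_K,\bQ/\bZ(2))\ra0.$$
The point $x_0$ splits off the cohomology of the ground field; write
$\tilde H^i$ for the quotient. As $H^4(K,\bZ(2))=H^3(K,\bQ/\bZ(2))$, we
must identify $\tilde H^4(X_K,\bZ(2))$ with $A(K)$.

Over $\bar K$, apply the blowup formula to the projection from a line.
It shows that $\tilde H^i(X_{\bar K},\bZ(2))$ is zero for $i\le2$, is
$h\otimes\bar K^*$ for $i=3$, and is $\CH^2(X_{\bar K})$ for $i=4$. The
Hochschild-Serre spectral sequence and Hilbert's Theorem 90 give an exact
sequence
$$0\ra\tilde H^4(X_K,\bZ(2))\ra\CH^2(X_{\bar K})^{\Gamma_K}
\stackrel{d_2}{\ra}\Br(K).$$
Pullback to $\cL$ and the projective bundle formula for $q$ give a
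Galois-equivariant morphism
$$R\Gamma(X_{\bar K},\bZ(2))\ra R\Gamma(F_{\bar K},\bZ(1))[-2]
=R\Gamma(F_{\bar K},\bG_m)[-3].$$
It induces the identity of $\bar K^*$ in degree three and $\iota$ in
degree four. Hence $d_2=\pm\partial\iota$.
\end{proof}

\begin{prop}\label{prop:neutral}
Suppose that $F$ carries a divisor $D$ of odd degree $n$ over $k$, and
that $\bar H^3_{nr}(X_{k(C)})=0$. Then $\xi$ is neutral.
\end{prop}
\begin{proof}
Move $D$ away from the finitely many lines through $x_0$. The divisor
$p_*q^*D$ has class $nh$. It is cut out by a homogeneous rational function
$s$ of degree $n$ on $\hat X$, which we normalize by $s(\hat x_0)=1$.

Let $\Sigma$ be a component of $p_*q^*D$ of odd multiplicity. Some
component of $q^*D$ covers $\Sigma$ with odd degree, so $F$ has a point
over an odd degree extension of $k(\Sigma)$. By Lemma~\ref{lemm:alpha}
and corestriction, $\alpha$ vanishes over $k(\Sigma)(C)$. Hence
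$(s)\cup\alpha$ is unramified on $\hat X_{k(C)}$.

Since $n$ is odd, the class
$$\xi(\hat\eta)+(s(\hat\eta))\cup\alpha=\xi(s(\hat\eta)\hat\eta)$$
does not depend on the lift $\hat\eta$ of the generic point. Computing it
with local sections of $\hat X\ra X$, we find that it is unramified on
$X_{k(C)}$ and vanishes at $x_0$. By our hypothesis it is zero with
coefficients in $\bQ/\bZ(2)$. It is then zero with coefficients in
$\bZ/2$, as this change of coefficients is injective on $H^3$ of a field
\cite{MS}.
\end{proof}

\section{Criteria for stable rationality}
\label{sect:criteria}

\subsection{Arbitrary ground fields}
\begin{theo}\label{theo:main}
Let $X\subset\bP^5$ be a smooth complete intersection of two quadrics
over a field $k$ of characteristic zero, containing no line over $k$.
The following are equivalent:
\begin{enumerate}
\item There is a variety $Y'$ over $k$ such that $X\times Y'$ is rational
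over $k$.
\item $X$ is universally $\CH_0$-trivial.
\item $X(k)\neq\emptyset$, and there exist over $k$ a divisor $D$ of odd
degree on $F$ and a codimension-two cycle $\cZ$ on $J\times X$, such that
$[\cZ_y]=\phi_D(y)$ for all geometric points $y$ of $J$.
\item $X(k)\neq\emptyset$, there is a divisor of odd degree on $F$ over
$k$, and $\bar H^3_{nr}(X_{k(C)})=0$.
\end{enumerate}
If $J$ is not simple over $k$, they are also equivalent to:
\begin{enumerate}
\setcounter{enumi}{4}
\item $X$ is stably rational over $k$.
\end{enumerate}
\end{theo}
\begin{proof}
Assume (1). We may take $Y'$ smooth and projective. It has a rational
point, so $X$ is a retract of the rational variety $X\times Y'$. This
gives (2).

Assume (2). Then $X$ has a zero-cycle of degree one, hence a rational
point. Propositions~\ref{prop:CH0} and \ref{prop:odd} give a divisor of
odd degree. Let $D$ be {\em any} such divisor, and $y$ the generic point
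of $J$, with $K=k(J)$. By (\ref{eq:phi}), $\phi_D(y)$ lies in $A(K)$. By
Proposition~\ref{prop:H3} it is the class of a cycle on $X_K$. The closure
of this cycle in $J\times X$ satisfies (3).

Assume (3), and let $\gamma\in A(K)$ for an arbitrary $K$. Since
$\iota(\gamma)$ is the class of a divisor over $K$, the class
$u_D(\gamma)$ comes from $\CH^2(X_K)$. By Lemma~\ref{lemm:u},
$y=n\gamma-u_D(\gamma)$ lies in $A(K)\cap J(K)$, and
$$ny=\phi_D(y)-u_D(y)=[\cZ_y]-u_D(y).$$
Thus $n^2\gamma$ comes from $\CH^2(X_K)$. By Proposition~\ref{prop:H3},
the odd integer $n^2$ kills $\bar H^3_{nr}(X_K)$. So does $4$, and (4)
follows.

Assume (4). By Proposition~\ref{prop:neutral} and
Theorem~\ref{theo:factor}, $X\times Y$ is stably rational, which gives
(1). If $J$ is not simple, then $Y$ is stably rational by
Propositions~\ref{prop:split} and \ref{prop:Y}, which gives (5). Finally,
(5) always implies (1).
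\end{proof}

Call $J$ {\em exceptional} if it is simple over $k$ and has a symmetric
endomorphism over $k$ generating a quadratic order of discriminant $1$
modulo $8$.

\begin{coro}\label{coro:stable}
Suppose that $J$ is not exceptional. Then $X$ is stably rational over $k$
if and only if one of the following holds:
\begin{itemize}
\item $X$ contains a line over $k$;
\item $X(k)\neq\emptyset$, $F$ contains a smooth geometrically connected
curve $Z$ over $k$ of genus one and odd degree, and $\phi_Z$ is the cycle
class map of a codimension-two cycle on $J\times X$ over $k$.
\end{itemize}
\end{coro}
\begin{proof}
A line makes $X$ rational. In the second case $J$ is not simple and
Theorem~\ref{theo:main} applies. Conversely, let $X$ be stably rational
without a line. Then $F$ has a divisor of odd degree. Since $J$ is not
exceptional, Proposition~\ref{prop:split} shows that it is not simple,
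and provides $Z$. The proof that (2) implies (3) applies with $D=Z$.
\end{proof}

\begin{ques}\label{ques:RM}
Suppose that $J$ is exceptional and $X$ satisfies conditions (1)--(4) of
Theorem~\ref{theo:main}. Is $X$ stably rational? By
Theorem~\ref{theo:factor}, it is equivalent to ask whether $Y$ is.
\end{ques}

\subsection{The real case}
\begin{theo}\label{theo:real}
Let $k=\bR$ and suppose that $X$ contains no real line. Conditions
(1)--(4) of Theorem~\ref{theo:main} hold if and only if $X(\bR)$ is
nonempty and connected and $F$ carries a real divisor of odd degree.
When $J$ is not simple over $\bR$, this is necessary and sufficient for
stable rationality.
\end{theo}
\begin{proof}
Universal $\CH_0$-triviality implies connectedness \cite{CTI}. For the
converse, assume that $X(\bR)$ is nonempty and connected. It suffices to
show that $\bar H^3_{nr}(X_K)=0$ for $K=\bR(C)$. We use Witt's theorem
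\cite{Witt}: a Brauer class of the function field of a real curve is zero
if it vanishes at almost all real points.

First, $\alpha$ is nonzero on exactly one component $O$ of $C(\bR)$.
There is at least one, by Witt's theorem and Lemma~\ref{lemm:alpha}. The
threefold $X$ is birational to the smooth quadric surface fibration over
$\bP^1$ given by the forms $Q'_t$ induced on $x_0^\perp/x_0$. A smooth
real fiber has no real points precisely when $Q'_t$ is definite, i.e.,
when $t$ lies below a real point of $C$ at which $\alpha\neq0$. As the
total space has real points, the components carrying $\alpha$ map onto
disjoint closed intervals of $\bP^1(\bR)$. The real locus maps onto the
complement of their interiors, so there is only one interval.

Let $\gamma\in A(K)$. If its degree is odd then $X_K$ is rational and
there is nothing to prove. Otherwise, since $C(K)\neq\emptyset$, the class
$\gamma$ corresponds to a divisor $\sum n_ic_i$ on $C_K$. Extend its
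class to a line bundle $N$ on $C\times C$, where the second factor has
function field $K$. Lemma~\ref{lemm:alpha} gives
$$\sum n_i\cores_{K(c_i)/K}\alpha(c_i)=\partial\iota(\gamma)=0.$$
Evaluating at a general real point $z$ of the second factor, we find that
the real line bundle $N(\bR)$ is trivial on $O\times\{z\}$. After twisting
$N$ by real points of the second factor, $N(\bR)$ is trivial on all the
tori making up $O\times C(\bR)$.

By Stone-Weierstrass approximation \cite[\S 12.3]{BCR}, $N$ has a
rational section without zeros or poles on $O\times C(\bR)$. By Witt's
theorem, $\mathrm{pr}_1^*\alpha$ vanishes on the function field of each
component of its divisor. We may therefore assume that $\alpha(c_i)=0$
for all $i$. Each $c_i$ then lifts to a conic over $K(c_i)$, so $\gamma$
comes from $\CH^2(X_K)$. We conclude by Proposition~\ref{prop:H3}.
\end{proof}

Let $\Omega$ be the set of real pencils of quadrics in $\bP^5$ whose base
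locus is smooth, has nonempty connected real locus, and contains no real
line. It is open in the Euclidean topology and nonempty, and none of its
members is rational over $\bR$ \cite[\S 11]{HTquad}.

\begin{coro}\label{coro:dense}
The threefolds that are stably rational over $\bR$ are dense in $\Omega$,
as are those that are not.
\end{coro}
\begin{proof}
A very general member has $\NS(J_{\bC})=\bZ\theta$. All divisors on $F$
then have even degree, which gives the second assertion.

For the first, fix a member of $\Omega$. Let $\Lambda=H_1(J(\bC),\bZ)$,
with its unimodular symplectic form and complex conjugation $\sigma$. The
eigenlattices $\Lambda^\pm$ are Lagrangian, and
$$0\neq[F]\in H^1(\bR,J)=\Lambda^+/(1+\sigma)\Lambda.$$
These data are locally constant on $\Omega$. Let $a\in\Lambda^+$
represent $[F]$. Some $b_0\in\Lambda^-$ has $\langle a,b_0\rangle$ odd.
Otherwise, unimodularity would give $z\in\Lambda$ with
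$a-2z\in(\Lambda^-)^\perp=\Lambda^-$, and then $a=(1+\sigma)z$.

The complex structures $I$ on $\Lambda_{\bR}$ compatible with $\sigma$
and the polarization correspond to the positive definite forms
$\langle\,\cdot\,,I\,\cdot\,\rangle$ on $\Lambda^+_{\bR}$. The local
period map from $\Omega$ to this space is open. Indeed, the discriminant
map to binary sextics is a submersion, as is the period map for curves
of genus two.

Choose $b\in b_0+2\Lambda^-$ with the line $\bR b$ very close to
$\bR Ia$. A small perturbation of the form makes $a$ orthogonal to
$b^\perp\cap\Lambda^+_{\bR}$, which means that $Ia\in\bR b$. For the
corresponding member of $\Omega$, the plane $\bR a+\bR b$ defines a real
elliptic curve $E\subset J$. Its degree divides $\langle a,b\rangle$, so
is odd. The class $[F]$ comes from $H^1(\bR,E)$, so $F/E$ has a real
point. The fiber over this point is a real curve of odd degree in $F$,
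and $X$ is stably rational by Theorem~\ref{theo:real}.
\end{proof}

\end{document}
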